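\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\def\<{\langle}
\def\>{\rangle}
\def\L{\Lambda}
\def\G{\Gamma}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\DeclareMathOperator{\Hom}{Hom}

\title{Relation modules do not detect one-relator groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
There is a two-generator virtually free group that has a cyclic relation module but no presentation of positive deficiency. It therefore has a relation gap. It is also the fundamental group of a finite $3$--complex that satisfies Wall's condition $D(2)$ and is not homotopy equivalent to any $2$--complex.
\end{abstract}

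\maketitle

\section{Introduction}

Write a finitely presented group as $F/R$, with $F$ free of finite rank. Its \emph{relation module} is the abelianization $R/R'$, on which the group acts by conjugation. Normal generators of $R$ give generators of the module. The \emph{relation gap problem} asks whether the module can ever be generated by fewer elements than are needed to normally generate $R$; see the survey \cite{harlander} by J Harlander.

M Dunwoody \cite{dunwoody} showed that given generators of the module need not lift to normal generators of $R$. M Bestvina and N Brady \cite{bb} found groups with finitely generated relation modules that are not finitely presented. Finitely presented candidates for a gap were studied by M Bridson and M Tweedale \cite{bt} and by K Gruenberg and P Linnell \cite{gl}, but the necessary lower bound on the number of relators was lacking. The simplest case was raised by Harlander: Must a group with a cyclic relation module be a one-relator group? M Linton \cite{lintonlift} proved that the answer is yes for right orderable groups.

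A companion problem is due to C\,T\,C Wall \cite{wall}. A finite connected complex $X$ satisfies \emph{condition $D(2)$} if $H_i(\tilde X;\Z)=0$ for $i>2$ and $H^3(X;B)=0$ for every local coefficient system $B$. Must $X$ be homotopy equivalent to a finite $2$--complex? Wall proved the analogous statement in all dimensions greater than $2$; for dimension $2$ see \cite{johnson}.

A single group answers all three questions. Let $S=GL_2(\F_3)$, and let
$$G=\< S,t\mid tzt^{-1}=b\>,\qquad\text{where}\quad z=\begin{pmatrix}-1&0\\0&-1\end{pmatrix},\quad b=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
As an HNN extension of a finite group, $G$ is virtually free.

\begin{theorem*}
The group $G$ has the presentation $\<c,t\mid c^6,\ (ctc^3t^{-1})^4c^{-3}\>$. Moreover:
\begin{enumerate}
\item The relation module of this presentation is cyclic.
\item Every connected $2$--complex with fundamental group $G$ has nonzero second integral homology. In particular, $G$ has deficiency $0$ and is not a one-relator group, and the presentation above has a relation gap.
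\item There is a finite $3$--complex with fundamental group $G$ that satisfies $D(2)$ but is not homotopy equivalent to any $2$--complex, finite or infinite.
\end{enumerate}
\end{theorem*}

Our construction has features in common with an argument of D Silver and S Williams \cite{sw}. For a nontrivial knot with Alexander polynomial $1$, they extend a periodic representation of the commutator subgroup to a wreath product. The twisted homology is then nonzero, because by J Milnor \cite{milnor} very few finite groups act freely on homology $3$--spheres. Here the aim is to make twisted homology vanish, and we use a group that does act freely. The group $S$ can be obtained from the period $2$ representation of the $(3,4)$ torus knot onto the binary tetrahedral group. Copies of $S$, joined end to end, form the commutator subgroup of $G$, which is perfect. The cohomology of the binary tetrahedral group gives (1). Wreath product representations of finite segments of the chain, together with a tower argument of J Howie \cite{howiepairs,howiealmost}, give (2). The passage to (3) follows an observation of M Dyer, described in \cite{bt,harlander}.

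We know of no earlier solution to these problems, although very recent announcements may have escaped us.

\section{Preliminary material}

\subsection{Review of relation modules}\label{review}
Let $H=F/R$, where $F$ is free of rank $d$. We write $[r]$ for the class of $r\in R$ in $R/R'$, and use additive notation. The group $H$ acts on the left by $h[r]=[uru^{-1}]$, where $u\in F$ is any lift of $h$. If $u^n\in R$, then $[u^n]$ is fixed by the image of $u$.

The relation module is the group of $1$--cycles of the Cayley graph. Thus there is an exact sequence of left $\Z H$--modules
\begin{equation}\label{crowell}
0\to R/R'\to(\Z H)^d\to\Z H\to\Z\to0 .
\end{equation}
The components of the first map are the Fox derivatives. For a free generator $a$, we denote the corresponding $\Z H$--linear map by $\partial_a\colon R/R'\to\Z H$.

\subsection{The groups $S$ and $G$}
Define elements of $S$ by
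$$c=-\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad c'=bcb^{-1}=-\begin{pmatrix}1&0\\1&1\end{pmatrix}.$$
The element $c$ has order $6$, and $c^3=z$. The squares of $c$ and $c'$ are elementary matrices, so $c$ and $c'$ generate the binary tetrahedral group $T=SL_2(\F_3)$. We have $S=T\rtimes\<b\>$ and $T=Q_8\rtimes\<c^2\>$. The quaternion group $Q_8$ is normal in $S$, with quotient the symmetric group $S_3$.

\begin{lemma}\label{presS}
$S=\<b,c\mid b^2,\ (cb)^4c^{-3}\>$.
\end{lemma}

\begin{proof}
In $S$ we have $cb=-\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$, whose fourth power is $z$. Hence the group $\tilde S$ defined by the presentation maps onto $S$. In $\tilde S$, the element $c^3=(cb)^4$ commutes with $c$ and $cb$, so it is central. The quotient by $\<c^3\>$ is $\<b,c\mid b^2,c^3,(cb)^4\>\cong S_4$. Abelianizing the relators shows that $c$ lies in the commutator subgroup of $\tilde S$. Therefore $\<c^3\>$ is a quotient of the Schur multiplier of $S_4$, which has order $2$. It follows that $|\tilde S|\le48=|S|$.
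\end{proof}

\begin{remark}
The second relator alone presents the group of the $(3,4)$ torus knot, with $b$ a meridian. Thus $T$ is the fundamental group of the $2$--fold branched cover of this knot. In the language of \cite{sw}, the commutator subgroup of the knot group maps onto $T$ with period $2$, and the induced cover of the branched cover is $\mathbb S^3$.
\end{remark}

Eliminating $b=tc^3t^{-1}$ by means of Lemma \ref{presS} gives
\begin{equation}\label{presG}
G=\<c,t\mid c^6,\ (ctc^3t^{-1})^4c^{-3}\>.
\end{equation}
The exponent sums of $c$ in the two relators are $6$ and $13$, and those of $t$ are $0$. Hence $H_1G\cong\Z$, generated by $t$. The group $S$ embeds in $G$, and the commutator subgroup $G'$ is the infinite amalgamated product
$$\cdots * S_{-1} * S_0 * S_1 * \cdots .$$
Here and in the next proof, $S_j$ denotes $t^jSt^{-j}$, and $b_j=t^jbt^{-j}\in S_j$ is identified with $z_{j+1}=t^{j+1}zt^{-j-1}\in S_{j+1}$. Since $b$ generates $H_1S$ while $z$ is trivial there, $G'$ is perfect. Its finitely generated subgroups behave differently.

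\begin{lemma}\label{noperfect}
Every finitely generated perfect subgroup of $G$ is trivial.
\end{lemma}

\begin{proof}
Such a subgroup lies in $G'$, and hence in a finite segment $C_{i,k}=S_i*\cdots*S_k$. We claim that $C_{i,k}$ has a homomorphism to a finite solvable group that is injective on each of $S_i,\dots,S_k$. For $k=i$ this holds because $S$ is solvable.

Suppose that $\alpha\colon C_{i,k-1}\to A$ is such a homomorphism. The element $s=\alpha(b_{k-1})$ has order $2$. Put $\bar S=S_k/\<z_k\>$, and consider the solvable wreath product $W=A^{\bar S}\rtimes\bar S$, in which $A$ sits as the group of constant functions. Identify $\<z_k\>$ with $\<s\>$ and choose a set-theoretic section $\tau\colon\bar S\to S_k$. The standard embedding of an extension in a wreath product,
$$g\mapsto\big(h\mapsto\tau(h)^{-1}g\,\tau(\bar g^{-1}h),\ \bar g\big),$$
embeds $S_k$ in $W$. As $z_k$ is central, it is sent to the constant function $s$. So this embedding and $\alpha$ combine to give the required homomorphism $C_{i,k}\to W$. The claim follows by induction.

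The kernel of the homomorphism acts freely on the Bass--Serre tree of $C_{i,k}$, so it is a free group. A perfect subgroup of $C_{i,k}$ has trivial image in a solvable group. It is therefore free as well as perfect, and hence trivial.
\end{proof}

\subsection{The relation module of $S$}
\emph{Throughout this subsection, $\L=\Z S$, and $M$ is the relation module of $S$ on the generators $b,c$.} Put
$$x=[b^2],\qquad y=[c^6],\qquad w_0=[(cb)^4c^{-3}],\qquad N=1+c+\cdots+c^5\in\L .$$
Then $bx=x$ and $cy=y$, and
$$\partial_bx=1+b,\qquad\partial_cx=0,\qquad\partial_by=0,\qquad\partial_cy=N.$$

\begin{definition}
An element $w\in M$ is \emph{admissible} if $w\in w_0+\L x$.
\end{definition}

By Lemma \ref{presS}, every admissible $w$ satisfies $M=\L w+\L x$. We seek one for which $\L w$ very nearly contains $y$. The essential prime is $2$.

Let $\Z_2$ be the ring of $2$--adic integers, and let $\G=\Z_2T$. Define orthogonal idempotents of $\G$ by
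$$e=\tfrac13(1+c^2+c^4),\qquad f=1-e.$$
Since $Q_8$ is a normal $2$--subgroup of $T$, the quotient of $\G$ by its radical is $\F_2[T/Q_8]\cong\F_2\times\F_4$. So there are two simple $\G$--modules: the trivial module $\F_2$, and a $2$--dimensional module $V$ with endomorphism ring $\F_4$. Their projective covers are $\G e$ and $\G f$. Let $M_T$ be the relation module of $T$ on the generators $c,c'$, tensored with $\Z_2$.

\begin{lemma}\label{split}
$M_T=P\oplus\Omega$, where $P\cong(\G e)^2$ and $\Omega=\G m_0$ for an element $m_0$ with $fm_0=m_0$.
\end{lemma}

\begin{proof}
Because $Q_8$ acts freely on $\mathbb S^3$, we have $H_2Q_8=0$. Also $H_1Q_8\cong(\Z/2)^2$, and $c^2$ acts on it nontrivially. By the universal coefficient theorem, $H^1(Q_8;\F_2)$ and $H^2(Q_8;\F_2)$ are both isomorphic to $V$ as $\<c^2\>$--modules. For a simple module $U$, the group $H^i(T;U)$ consists of the $c^2$--invariants of $H^i(Q_8;\F_2)\otimes U$. Hence, for $i=1,2$,
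$$H^i(T;\F_2)=0\qquad\text{and}\qquad H^i(T;V)\cong\F_4 .$$

In the minimal projective resolution $P_*\to\Z_2$ over $\G$ we have $\Hom_\G(P_i,U)\cong H^i(T;U)$. So the resolution begins
$$\G f\to\G f\to\G e\to\Z_2\to0 .$$
Let $\Omega$ be the image of the first map shown, and let $m_0$ be the image of $f$. Compare the exact sequence $0\to\Omega\to\G f\to\G e\to\Z_2\to0$ with \eqref{crowell}. Schanuel's lemma gives
$$M_T\oplus\G f\oplus\G\cong\Omega\oplus\G^2\oplus\G e .$$
Since $\G=\G e\oplus\G f$ and the Krull--Schmidt theorem holds over $\G$, we may cancel to obtain $M_T\cong\Omega\oplus(\G e)^2$.
\end{proof}

\begin{lemma}\label{two}
There is an admissible $w$ with $y\in\L w+4M$.
\end{lemma}

\begin{proof}
Write $\hat\L=\Z_2S$ and $\hat M=\Z_2\otimes M$. The substitution $c'\mapsto bcb^{-1}$ induces a $\G$--linear map $\iota\colon M_T\to\hat M$. The group $\<b,c\mid b^2\>$ is the semidirect product of the free group on $c,c'$ with $\<b\>$, and $S=T\rtimes\<b\>$. So $b^2$ and the relations of $T$ together present $S$, and
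\begin{equation}\label{gen}
\hat M=\hat\L x+\hat\L\,\iota(M_T).
\end{equation}

The class of $c^6$ in $M_T$ is fixed by $c$ and maps to $y$. Write it as $y_P+y_\Omega$, according to Lemma \ref{split}. Both components are fixed by $c$. Since $P$ is projective over $\Z_2\<c\>$, we have $y_P=Nm$ for some $m\in P$. As $Ne=N$, we may assume that $em=m$. Define
$$v=\iota(m+m_0)\in\hat M.$$
Then $ev=\iota(m)$ and $fv=\iota(m_0)$. Hence $\hat\L v$ contains $\iota(m)$ and $\iota(\Omega)$, and so $y\in\hat\L v$.

We claim that $\hat M=\hat\L v+\hat\L x$. It is enough to show that a homomorphism $\varphi$ from $\hat M$ to a simple $\hat\L$--module $U$ vanishes if it kills $v$ and $x$. The module $U$ is a simple module for $S/Q_8\cong S_3$ over $\F_2$. It is therefore trivial or $2$--dimensional.

If $U$ is $2$--dimensional, then $\Hom_\G(\G e,U)=eU=0$. So $\varphi$ kills $\iota(P)$. It also kills $\iota(\Omega)$ and $x$, and hence $\varphi=0$ by \eqref{gen}.

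Suppose that $U=\F_2$. The exponent sum of $c$ defines an $S$--invariant homomorphism $\sigma\colon\hat M\to\Z_2$, with $\sigma(x)=0$, $\sigma(w_0)=1$ and $\sigma(y)=6$. Since $w_0$ and $x$ generate $\hat M$, we have $\varphi=\varphi(w_0)\,\sigma$ modulo $2$. The map $\sigma$ vanishes on $\iota(\Omega)$, because $f$ has augmentation $0$. Therefore $6=\sigma(y)=6\,\sigma(\iota(m))$, and $\sigma(v)=1$. Thus $\varphi(w_0)=\varphi(v)=0$, and again $\varphi=0$. This proves the claim.

Now work over the finite ring $\bar\L=\L/4\L$, and identify $\hat M/4\hat M$ with $M/4M$. Both $v$ and $w_0$ generate the module $M/(\L x+4M)$. In this module write $w_0=\lambda v$, and let $I\subset\bar\L$ be the annihilator of $v$. Then $\bar\L\lambda+I=\bar\L$. By a lemma of Bass \cite[(20.9)]{lam}, if an element $\lambda$ and a left ideal $I$ of a semilocal ring generate the unit left ideal, then $\lambda+I$ contains a unit $u$. So $uv$ is congruent modulo $4M$ to an admissible element $w$. In $M/4M$ we have $y\in\bar\L v=\bar\L uv=\bar\L w$.
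\end{proof}

\begin{lemma}\label{three}
There is an admissible $w$ with $y\in\L w+9M$.
\end{lemma}

\begin{proof}
Define a $\L$--linear map $\rho\colon M\to\L x$ by $\rho(m)=(\partial_bm)\,x$. It kills $y$, and on $\L x$ it is multiplication by $2$. The element $w=w_0-5\rho(w_0)$ is admissible, and $\rho(w)=-9\rho(w_0)$. Write $y=\beta w+\xi$ with $\beta\in\L$ and $\xi\in\L x$. Applying $\rho$ shows that $2\xi\in9M$. Hence $\xi=5(2\xi)-9\xi\in9M$.
\end{proof}

These two congruences can be turned into an exact equation.

\begin{prop}\label{key}
There is an admissible $w$ such that $6y\in\L w$ and $y\in\L w+6M$.
\end{prop}

\begin{proof}
By the Chinese remainder theorem there is an admissible $w_1$ congruent to the element of Lemma \ref{two} modulo $4M$, and to that of Lemma \ref{three} modulo $9M$. Then $y=9y-8y$ lies in $\L w_1+36M$. Since $M=\L w_1+\L x$, we can write
$$y=\beta w_1+36\,\xi,\qquad\beta\in\L,\quad\xi\in\L x .$$
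Let $D=\partial_cw_1\in\L$. Applying $\partial_c$ to this equation gives $N=\beta D$. The element
$$w=w_1+6D\xi$$
is admissible, and
$$\beta w=y-36\,\xi+6N\xi .$$
Hence $y\in\L w+6M$. Multiply the last equation by $N$. Since $Ny=6y$ and $N^2=6N$, the result is $N\beta w=6y$.
\end{proof}

\subsection{Towers of infinite cyclic covers}
The following argument is due to Howie \cite{howiepairs,howiealmost}, and the step concerning cyclic covers goes back to J\,F Adams \cite{adams}. We include the proof for completeness.

\begin{prop}\label{tower}
Let $L$ be a connected $2$--complex, not necessarily finite, with $H_2L=0$ and $H_1L$ torsion-free. Then every element of finite order in $\pi_1L$ lies in a finitely generated perfect subgroup.
\end{prop}

\begin{proof}
After a homotopy equivalence we may assume that $L$ is a simplicial $2$--complex. Consider the following condition on a $2$--complex:
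\begin{equation}\tag{$*$}
H_2(\,\cdot\,;\F_p)=0\quad\text{for every prime }p.
\end{equation}
The complex $L$ satisfies $(*)$ by the universal coefficient theorem. The condition passes to subcomplexes, since there are no $3$--cells. It also passes to infinite cyclic covers. Indeed, the chain groups of such a cover are free modules over $\F_p[s^{\pm1}]$, where $s$ generates the covering group. A nonzero $2$--cycle has the form $(s-1)^k\zeta$ with $\zeta$ not divisible by $s-1$. Then $\zeta$ is a cycle, and it projects to a nonzero $2$--cycle in the base.

Let $g\in\pi_1L$ have order $n$. Choose a finite connected simplicial $2$--complex $Y$ with $\pi_1Y\cong\Z/n$, and a based simplicial map $h_0\colon Y\to L$ that carries a generator to $g$. Let $L_0=h_0(Y)$. Suppose that a simplicial map $h_i$ from $Y$ onto $L_i$ has been defined, and that $H_1L_i$ is infinite. Then $L_i$ has a connected infinite cyclic cover. Since $\pi_1Y$ is finite, $h_i$ lifts to a map $h_{i+1}$ into this cover. Let $L_{i+1}=h_{i+1}(Y)$.

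The covering projection maps $L_{i+1}$ onto $L_i$. If this map were injective on vertices, it would be an isomorphism, and its inverse would be a section of the cover. This is impossible, so $L_{i+1}$ has more vertices than $L_i$. As no $L_i$ has more vertices than $Y$, the process ends with a complex $L_k$ for which $H_1L_k$ is finite.

The complex $L_k$ satisfies $(*)$, so $H_1L_k$ has no $p$--torsion for any $p$. Hence $\pi_1L_k$ is perfect. Its image in $\pi_1L$ is a finitely generated perfect subgroup, and it contains $g$ because $h_0$ factors through $L_k$.
\end{proof}

\section{Proof of the Theorem}

The presentation was obtained in \eqref{presG}. Let $M_G$ be its relation module. The substitution $c\mapsto c$, $b\mapsto tc^3t^{-1}$ induces a $\L$--linear map $j\colon M\to M_G$, where $\L=\Z S\subset\Z G$. The relators of \eqref{presG} have classes $j(y)$ and $j(w_0)$, so $j(M)$ generates $M_G$. The substitution sends $b^2$ to $tc^6t^{-1}$, and therefore
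\begin{equation}\label{shift}
j(x)=t\,j(y).
\end{equation}

Let $w$ be the element given by Proposition \ref{key}, and put $B=M_G/\Z G\,j(w)$. Denote the images of $x$ and $y$ in $B$ by $\bar x$ and $\bar y$. Since $M=\L w+\L x$, the module $B$ is generated by $\bar x$. By \eqref{shift}, it is also generated by $\bar y$. From $6y\in\L w$ we get $6\bar y=0$, and hence $6B=0$. From $y\in\L w+6M$ we get $\bar y\in6B$. Thus $\bar y=0$ and $B=0$. So $M_G$ is generated by $j(w)$, which proves (1).

Suppose that $L$ is a connected $2$--complex with $\pi_1L\cong G$ and $H_2L=0$. Since $H_1L\cong\Z$, Proposition \ref{tower} places the involution $z$ in a finitely generated perfect subgroup of $G$. This contradicts Lemma \ref{noperfect}.

The complex of a finite presentation of $G$ with positive deficiency would have Euler characteristic at most $0$ and first Betti number $1$. Its second homology would then vanish, which we have excluded. Together with \eqref{presG}, this shows that $G$ has deficiency $0$. As $G$ is not cyclic, it is not a one-relator group. In particular, the relation subgroup of \eqref{presG} needs two normal generators, while its abelianization needs one module generator. This proves (2).

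Finally, let $K$ be the presentation complex of \eqref{presG}. The module $C_2(\tilde K)$ has a basis $e_1,e_2$ with $\partial e_1=j(y)$ and $\partial e_2=j(w_0)$, where $M_G$ is regarded as the group of $1$--cycles of $\tilde K$. Write $w=w_0+\gamma x$ with $\gamma\in\L$, and put $e_2'=e_2+\gamma te_1$. By \eqref{shift}, $\partial e_2'=j(w)$. By (1), there is $\mu\in\Z G$ with $j(y)=\mu\,j(w)$. Hence $e_1'=e_1-\mu e_2'$ is a cycle, and $e_1',e_2'$ is again a basis of $C_2(\tilde K)$.

By the Hurewicz theorem, $e_1'$ is represented by a map $\mathbb S^2\to K$. Attach a $3$--cell along this map to obtain a finite complex $X$ with $\pi_1X\cong G$. The boundary map $C_3(\tilde X)\to C_2(\tilde X)$ is the inclusion of a direct summand. So $H_3(\tilde X;\Z)=0$ and $H^3(X;B')=0$ for every local system $B'$, and $X$ satisfies $D(2)$.

Cancelling the $3$--cell against $e_1'$, we see that the homology of $X$ is that of a chain complex $\Z\to\Z^2\to\Z$. Since $H_0X\cong H_1X\cong\Z$, the first map is injective, and $H_2X=0$. By (2), $X$ is not homotopy equivalent to a $2$--complex. This proves (3). \qed

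\end{document}
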